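\documentclass[10pt]{article}
\usepackage[a4paper,centering,hscale=0.7,vscale=0.75]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coroll}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bfseries On Tracy--Widom fluctuations of pulled fronts\\ in semilinear parabolic SPDEs\par}
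\vskip 1.5em
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the speed and the fluctuations of the front in the Fisher--KPP equation on $\R$ with linear multiplicative space-time white noise of fixed strength. The front wanders on the scale $t^{1/3}$. Its rescaled position converges, with all moments, to the GSE, GUE or GOE Tracy--Widom law, according to whether the exponential decay rate of the initial datum is above, at, or below the critical value. The proof combines a comparison principle, which removes the dissipative part of the drift from the equations for the solution and for its Malliavin derivative, with the convergence of the KPZ equation to the directed landscape.
\end{abstract}

\section{Introduction}
Let $u\geq0$ solve the stochastic reaction-diffusion equation
\begin{equation}\label{eq:0}
\partial_tu=\tfrac12\partial_x^2u+f(u)+u\,\xi,\qquad u(0)=u_0,
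\end{equation}
on the real line. Here $\xi$ is space-time white noise, the product is taken in the It\^o sense, $f$ is a nonlinearity of KPP type such as $au-u^2$ or $au-u^3$, and $u_0$ is bounded and decays exponentially at $+\infty$ (see \S\ref{ssec:ass} for the hypotheses). The equation describes a population with a randomly fluctuating growth rate that invades empty space. For a fixed level $\theta>0$, the position of the front is
\[
X_t:=\sup\{x\geq0:\ u(t,x)\geq\theta\},\qquad \sup\varnothing:=0.
\]

Without noise the front is \emph{pulled}: its speed is dictated by the linearization at zero. Bramson \cite{Br} showed that the correction to linear motion is $-\frac3{2c}\log t$, $-\frac1{2c}\log t$, or bounded, according to whether the decay rate of $u_0$ is larger than, equal to, or smaller than the minimal speed $c$. The effect of multiplicative noise has been discussed in the physics literature since 2000. Rocco, Ebert and van Saarloos \cite{REvS} predicted, with numerical support, that a pulled front wanders subdiffusively, like $t^{1/4}$. Tripathy, Rocco, Casademunt and van Saarloos \cite{TvS,TRCvS} argued that the leading edge is governed by the KPZ equation, whose exponent in one dimension is $1/3$. See \cite[\S3.3]{Pa} for a review.

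As far as we know, no rigorous result on the size of these fluctuations is available. The theorems on noisy KPP fronts in \cite{MS,MMQ} concern noise proportional to $\sqrt u$ near zero, which destroys the leading edge. Fluctuations of pushed fronts are studied in \cite{EFHP}. In a random medium that does not depend on time, pulled fronts have Gaussian fluctuations of order $t^{1/2}$ \cite{No}. For \eqref{eq:0} on a circle, where there is no front, survival for weak noise and extinction for strong noise are proved in \cite{KKMS}.

We solve the problem for \eqref{eq:0}. Suppose that $a:=f'(0)>1/24$ and set $c:=\sqrt{2a-1/12}$. Let $\lambda$ be the smaller of $c$ and the decay rate of $u_0$, and let $v:=(c^2+\lambda^2)/(2\lambda)$. We prove (Theorem~\ref{thm:main}) that, in law and with all moments,
\[
\frac{\lambda\,(X_t-vt)}{(t/2)^{1/3}}\longrightarrow
\begin{cases}
\chi_{\rm GSE}&\text{if the decay rate of $u_0$ exceeds $c$},\\
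\chi_{\rm GUE}&\text{if it equals $c$},\\
2^{-2/3}\chi_{\rm GOE}&\text{if it is smaller than $c$},
\end{cases}
\]
where the limits are Tracy--Widom variables. The wandering exponent is therefore $1/3$, and Bramson's three regimes correspond to the three classical ensembles. The first case includes step functions and compactly supported data. Although the limit does not depend on $f$, it cannot be found by linearizing: the fundamental solution of the linear equation has GUE fluctuations \cite{ACQ}, not GSE ones.

The starting point is an idea of Marinelli \cite{Ma}. He bounds the Malliavin derivative of the solution to a dissipative equation by observing that it solves a linear SPDE with a nonpositive random potential, which a comparison principle allows one to discard. We apply this observation twice. Applied to \eqref{eq:0} itself, it places $u$ between two partition functions of a directed polymer, and we show that on the scale $t^{2/3}$ the nonlinearity acts on the polymer as a straight absorbing wall. Applied to the Malliavin derivative, it gives the spatial decorrelation needed to prove that $u$ reaches the level $\theta$ close to the predicted position.

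Replacing a KPP nonlinearity by a Dirichlet condition is a familiar device for deterministic fronts (see, e.g., \cite{HNRR}). The laws attached to a wall were found by Baik and Rains \cite{BR} for discrete models, and predicted for the continuum polymer in \cite{GLD,BLD}. We take as given the known tail bounds and scaling limits for the KPZ equation and for last passage percolation, in particular the theorem of Wu \cite{Wu}. The linearity of the noise coefficient is used throughout, and coefficients that are linear only near zero are not covered.

\section{Preliminaries}
\subsection{Assumptions and notation}\label{ssec:ass}
The function $f\in C^1(\R_+)$ is bounded above and satisfies $f(0)=0$, $a:=f'(0)>1/24$, and
\[
f'(u)\leq a,\qquad f(u)\geq u\bigl(a-g(u)\bigr),\qquad g(u):=L(u^\alpha+u^m),
\]
for all $u\geq0$ and some constants $L>0$, $0<\alpha\leq m$. We set $\gamma:=a-1/24$ and $c:=\sqrt{2\gamma}$.

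The datum $u_0\geq0$ is deterministic, measurable and bounded, and falls into one of three cases:
\begin{itemize}
\item[(a)] $u_0$ is not a.e.\ zero and $u_0(x)=O(e^{-\lambda_0x})$ as $x\to+\infty$, for some $\lambda_0>c$;
\item[(b)] $e^{cx}u_0(x)$ stays between two positive constants for large $x$;
\item[(c)] $e^{\lambda x}u_0(x)$ stays between two positive constants for large $x$, for some $\lambda\in(0,c)$.
\end{itemize}
In cases (a) and (b) we put $\lambda:=c$. In all cases
\[
v:=\frac\lambda2+\frac\gamma\lambda,\qquad \rho:=v-\lambda,
\]
so that $\rho=0$ in cases (a) and (b), and $\rho>0$ in case (c). A translation in space changes $X_t$ by a bounded amount. We may thus assume that $\int_0^1u_0>0$, and that $\inf_{x\geq0}e^{\lambda x}u_0(x)>0$ in cases (b) and (c). Note that $e^{\lambda x}u_0(x)$ is always bounded on $\R$.

Let $(\cF_t)$ be the completed filtration of $\xi$, and $p_t$ the heat kernel of $\frac12\partial_x^2$. A \emph{solution} is a predictable mild solution in the sense of \cite{Wa} whose moments of every order are bounded uniformly in space and locally uniformly in time. A \emph{datum at time $s$} is an $\cF_s$-measurable random field whose moments of every order are bounded in space. Relations between random fields are meant almost surely at each point. They then hold almost surely both almost everywhere and on a countable dense set, which suffices because solutions are continuous after the initial time.

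The letters $C$ and $\kappa$ denote positive constants that may change from line to line and may depend on $f$, $\lambda$ and $\theta$. From Theorem~\ref{thm:tail} on they may also depend on $u_0$.

The Tracy--Widom laws are normalized as in \cite{BR}. If $q$ is the Hastings--McLeod solution of Painlev\'e II, with $q\sim\operatorname{Ai}$ at $+\infty$, then $F_{\rm GUE}(s)=\exp(-\int_s^\infty(x-s)q(x)^2dx)$ and
\[
F_{\rm GOE}(s)=F_{\rm GUE}(s)^{1/2}\exp\Bigl(-\frac12\int_s^\infty q\Bigr),\qquad
F_{\rm GSE}(s)=F_{\rm GUE}(s)^{1/2}\cosh\Bigl(\frac12\int_s^\infty q\Bigr).
\]

\subsection{The Green function and the polymer measure}
Let $Z(s,x;t,y)$ be the solution to $\partial_tZ=\frac12\partial_y^2Z+Z\xi$ started from $\delta_x$ at time $s$, and set
\[
\cZ(s,x;t,y):=\frac{Z(s,x;t,y)}{p_{t-s}(y-x)},\qquad G(s,x;t,y):=e^{(t-s)/24}Z(s,x;t,y).
\]
We use the following facts from \cite{AJRS}; see also \cite{AKQ}, and \cite{BC} for the second moment.
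\begin{itemize}
\item[(Z1)] $\cZ$ is continuous and strictly positive on $\{s\leq t\}$, and $Z(s,\cdot;t,\cdot)$ depends only on the noise between times $s$ and $t$. The kernel $Z$ satisfies the Chapman--Kolmogorov equation and is totally positive. In particular, for $x\leq x'$ and $y\leq y'$,
\[
Z(s,x;t,y)\,Z(s,x';t,y')\geq Z(s,x;t,y')\,Z(s,x';t,y).
\]
\item[(Z2)] The law of $\cZ$ is invariant under space-time translations, time reversal, and the shears $(t,x)\mapsto(t,x+\nu t)$. Hence, for fixed $s<t$, the law of $(x,y)\mapsto\cZ(s,x;t,y)$ is invariant under exchange of $x$ and $y$ and under separate translations of $x$ and $y$.
\item[(Z3)] $\E\cZ(0,0;t,0)^2\leq Ce^t$. The mean of $\sup\{\cZ(0,x;t,y):t\leq2,\ |x|,|y|\leq r\}$ is finite and grows at most polynomially in $r$.
\item[(Z4)] Almost surely, for all $s<t$ and $x,y$ there is a probability measure $Q_{s,x;t,y}$ on continuous paths $\pi$ from $(s,x)$ to $(t,y)$ under which the positions at times $t_1<\dots<t_k$ have density
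\[
Z(s,x;t,y)^{-1}\,Z(s,x;t_1,x_1)Z(t_1,x_1;t_2,x_2)\cdots Z(t_k,x_k;t,y).
\]
This polymer measure is stochastically increasing in $x$ and $y$.
\end{itemize}
We also need the following consequence of \cite{CG1,CG2,CGH}, for which see \cite[Proposition~2.2]{DZ}: for $t\geq1$ and $R\geq0$,
\begin{equation}\label{eq:tails}
\P\Bigl(\sup_{0\leq y\leq t^{2/3}}|\log G(0,0;t,y)|>Rt^{1/3}\Bigr)\leq Ce^{-\kappa R^{3/2}}.
\end{equation}
For $b\in\R$, the kernel with a wall at $b$ is
\[
G_b(s,x;t,y):=G(s,x;t,y)\,Q_{s,x;t,y}(\min\pi\geq b).
\]
By the Markov property of $Q$, it satisfies the Chapman--Kolmogorov equation.

\subsection{Maximal estimates for the linear equation}
Estimates similar to the first two below appear in \cite{DZ}. We give short proofs of the forms we need.

\begin{lemma}\label{lm:sheet}
Let $\tau:=t-s\geq1$ and $x_0,y_0\in\R$. There is a random variable $K\geq0$, with $\P(K>R)\leq Ce^{-R}$, such that for all $x,y\in\R$
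\begin{equation}\label{eq:sheet}
\Bigl|\log G(s,x;t,y)+\frac{(x-y)^2}{2\tau}\Bigr|\leq\tau^{1/3}K+\tau^{-1/3}\bigl(|x-x_0|+|y-y_0|\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Put $h(x,y):=\log G(s,x;t,y)$ and $d:=\tau^{2/3}$. For $x,y\in[0,d]$, (Z1) gives
\[
h(0,y)+h(x,0)-h(0,0)\leq h(x,y)\leq h(0,y)+h(x,d)-h(0,d),
\]
and $(x-y)^2/\tau\leq\tau^{1/3}$. By (Z2) and \eqref{eq:tails}, the supremum over $[0,d]^2$ of the left-hand side of \eqref{eq:sheet} exceeds $R\tau^{1/3}$ with probability at most $Ce^{-\kappa R^{3/2}}$. By (Z2) the same holds on each square $(x_0+id,y_0+jd)+[0,d]^2$. Use this bound with $(R+|i|+|j|-2)^+$ in place of $R$, and sum over $i,j\in\mathbb Z$.
\end{proof}

\begin{lemma}\label{lm:tube}
Let $\tau:=t-s\geq1$, $b\in\R$ and $R>0$. Outside an event of probability $Ce^{-\kappa R^2}$,
\[
G_b(s,x;t,y)\geq\tfrac12G(s,x;t,y)\qquad\text{for all }x,y\geq b+R\tau^{2/3}.
\]
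\end{lemma}
\begin{proof}
Let $Q:=Q_{0,0;\tau,0}$. By monotonicity in the endpoints, translation invariance and Markov's inequality, it suffices to show that
\begin{equation}\label{eq:ann}
\E\,Q\bigl(\max|\pi|>R\tau^{2/3}\bigr)\leq Ce^{-\kappa R^2}.
\end{equation}
Fix $0\leq r<r'\leq\tau$ and $\nu\in\R$. Denoting by $\mathsf E$ the average over a Brownian bridge $B$ from $(0,0)$ to $(\tau,0)$, one has
\[
\cZ(0,0;\tau,0)\,Q\bigl[e^{\nu(\pi_{r'}-\pi_r)}\bigr]
=\mathsf E\bigl[e^{\nu(B_{r'}-B_r)}\cZ(0,0;r,B_r)\cZ(r,B_r;r',B_{r'})\cZ(r',B_{r'};\tau,0)\bigr].
\]
The exponential shifts the Gaussian vector $(B_r,B_{r'})$ by a deterministic amount and produces a factor at most $e^{\nu^2(r'-r)/2}$. The three random kernels are independent, and by (Z2) the shift does not change their laws. Thus
\[
Q\bigl[e^{\nu(\pi_{r'}-\pi_r)}\bigr]\leq e^{\nu^2(r'-r)/2}\,G'/G(0,0;\tau,0),
\]
where $G'$ has the law of $G(0,0;\tau,0)$. By Lemma~\ref{lm:sheet}, the last ratio is at most $e^{R^2\tau^{1/3}/4}$ outside an event of probability $Ce^{-R^2/8}$. Taking $\nu=\pm R\tau^{1/6}(r'-r)^{-1/2}$ yields
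\[
\E\,Q\bigl(|\pi_{r'}-\pi_r|>R\tau^{1/6}(r'-r)^{1/2}\bigr)\leq Ce^{-R^2/8}.
\]
Under the averaged measure $\E Q$, the continuous process $r\mapsto\tau^{-2/3}\pi_{\tau r}$ on $[0,1]$ therefore has sub-Gaussian increments for the metric $|r-r'|^{1/2}$, uniformly in $\tau$. Dudley's chaining bound gives \eqref{eq:ann}.
\end{proof}

\begin{lemma}\label{lm:max}
Let $\zeta(t,y):=\int_0^1G(0,x;t,y)\,dx$ and $\zeta^*_\tau:=1\vee\sup_{0<t\leq\tau,\,y\in\R}\zeta(t,y)$. Then
\[
\P\bigl(\zeta^*_\tau>e^{R\tau^{1/3}}\bigr)\leq Ce^{-\kappa R}\qquad\text{for all }\tau,R\geq1.
\]
\end{lemma}
\begin{proof}
Set $\zeta(0,\cdot):=1_{[0,1]}$ and $\mathcal N_t:=\int\zeta(t,y)\,dy$. Integrating the upper bound for $G$ in \eqref{eq:sheet} gives $\P(\mathcal N_{\tau+1}>e^{R\tau^{1/3}})\leq Ce^{-\kappa R}$. The lower bound gives a constant $C_0$ such that, for all integers $0\leq k\leq\tau$ and all $x$,
\[
\P\Bigl(\int G(k,x;\tau+1,y)\,dy<e^{-C_0\tau^{1/3}}\Bigr)\leq\frac14.
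\]
These events are independent of $\cF_k$. Apply Markov's inequality, conditionally on $\cF_k$, to the $\zeta(k,x)\,dx$-measure of the set of $x$ for which they occur. By the Chapman--Kolmogorov equation,
\[
\P\bigl(\mathcal N_{\tau+1}\geq\tfrac12e^{-C_0\tau^{1/3}}\mathcal N_k\bigm|\cF_k\bigr)\geq\tfrac12.
\]
Decomposing according to the first $k$ with $\mathcal N_k>e^{R\tau^{1/3}/2}$, we get
\[
\P\Bigl(\max_{k\leq\tau}\mathcal N_k>e^{R\tau^{1/3}/2}\Bigr)
\leq2\,\P\bigl(\mathcal N_{\tau+1}>\tfrac12e^{(R/2-C_0)\tau^{1/3}}\bigr)\leq Ce^{-\kappa R}.
\]
By (Z3) and the decay of the heat kernel, $\zeta_1^*$ and $\sup_{1\leq t\leq2,\,y\in\R}G(0,0;t,y)$ have finite mean. Hence the supremum of $\zeta$ over $[k+1,k+2]\times\R$ has conditional mean at most $C\mathcal N_k$ given $\cF_k$. The probability that it exceeds $e^{R\tau^{1/3}/2}\mathcal N_k$ for some $k\leq\tau$, or that $\zeta_1^*>e^{R\tau^{1/3}}$, is at most $C\tau e^{-R\tau^{1/3}/2}\leq Ce^{-R/4}$.
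\end{proof}

\subsection{Scaling limits}\label{ssec:lim}
The directed landscape $\cL(s,x;t,y)$, $s<t$, constructed in \cite{DOV}, is a continuous random function satisfying
\[
\cL(s,x;t,y)=\max_z\bigl(\cL(s,x;r,z)+\cL(r,z;t,y)\bigr),\qquad s<r<t.
\]
Its law is invariant under translations and under the scaling $\cL\mapsto\nu^{-1}\cL(\nu^3s,\nu^2x;\nu^3t,\nu^2y)$. Moreover, $2^{2/3}\sup_x\cL(0,x;1,0)$ has law $F_{\rm GOE}$ \cite{Jo2,CQR}. Set
\[
\sigma_T:=(T/2)^{1/3},\qquad d_T:=2^{1/3}T^{2/3}.
\]
Wu \cite{Wu} proved that, in law for the locally uniform topology on $\{s<t\}$,
\begin{equation}\label{eq:Wu}
\sigma_T^{-1}\log G(Ts,d_Tx;Tt,d_Ty)\longrightarrow\cL(s,x;t,y)\qquad\text{as }T\to\infty.
\end{equation}

To identify limit laws we shall use last passage percolation with independent exponential weights of mean one on $\mathbb Z^2$. Given $k\in\mathbb N$, assign to $(i,j)$ the time $(i+j)/(2k)$ and the position $(i-j)/(2(2k)^{2/3})$. Real times are rounded down to multiples of $1/k$, and positions are rounded down to the lattice. The value of an up-right path is obtained by subtracting $2$ from each of its weights, summing over all its vertices but the first, and dividing by $2^{4/3}k^{1/3}$. Let $\Lambda_k(s,x;t,y)$ be the largest value of a path from $(s,x)$ to $(t,y)$, and $\Lambda_k^+(s,x;t,y)$ the largest value among paths with nonnegative positions. The following holds as $k\to\infty$.
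\begin{itemize}
\item[(P1)] $\Lambda_k\to\cL$ in law, locally uniformly \cite{DV}.
\item[(P2)] The law of $\Lambda_k^+(0,0;1,0)$ tends to $F_{\rm GSE}$ \cite{BBCS}. The law of $\max_{x\geq0}\Lambda_k^+(0,x;1,0)$ tends to $F_{\rm GUE}$. Indeed, by the zero-temperature case of \cite[Theorem~1.4]{BW}, the passage time within $\{i\geq j\}$ from $(1,1)$ to $\{i+j=2k+1\}$ has the law of the unrestricted passage time from $(1,1)$ to $(k,k+1)$, to which \cite{Jo1} applies.
\item[(P3)] Consider the optimal unrestricted path to $(1,0)$, either from $(0,0)$ or from the line $\{t=0\}$. It leaves $[-M,M]$ with probability at most $Ce^{-\kappa M}+o(1)$ \cite{BGZ,BBF}.
\end{itemize}

\section{The comparison principle and Malliavin derivatives}
For a random field $V\geq0$, define
\[
Z^V(s,x;t,y):=e^{a(t-s)}Z(s,x;t,y)\,Q_{s,x;t,y}\Bigl[\exp\Bigl(-\int_s^tV(r,\pi_r)\,dr\Bigr)\Bigr].
\]
This kernel is nonnegative and decreasing in $V$. The next lemma is thus a quantitative form of the comparison principle used in \cite[\S5]{Ma}.

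\begin{lemma}\label{lm:comp}
Let $V\geq0$ be bounded and predictable, let $S$ be predictable with second moments bounded on each $[0,T]\times\R$, and let $\phi$ be a datum at time zero. The mild solution, with second moments bounded in the same sense, to
\begin{equation}\label{eq:lin}
\partial_tU=\tfrac12\partial_x^2U+(a-V)U+S+U\xi,\qquad U(0)=\phi,
\end{equation}
is
\[
U(t,y)=\int\phi(x)Z^V(0,x;t,y)\,dx+\int_0^t\!\!\int S(s,x)Z^V(s,x;t,y)\,dx\,ds.
\]
\end{lemma}
\begin{proof}
For $V=0$ this is the variation of constants formula. It is checked by inserting the mild equation for $Z$ and using the stochastic Fubini theorem, which applies by (Z3) and the independence of $Z(s,x;\cdot,\cdot)$ from $\cF_s$.

In general, apply that formula with source $S-VU$ and iterate. By (Z4), the terms containing $k$ factors $V$ and no factor $U$ are those obtained from the term of order $k$ in the series of the exponential. The remainder after order $k$ is bounded by
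\[
\frac{t^k\|V\|_\infty^{k+1}}{k!}\int_0^t\!\!\int|U(s,x)|\,Z^0(s,x;t,y)\,dx\,ds.
\]
The integral has finite mean, so the remainder tends to zero almost surely.
\end{proof}

\begin{prop}\label{prop:wp}
For every datum $\phi\geq0$ at time $s$, the equation in \eqref{eq:0} has a unique nonnegative solution $u(t)=:\Phi_{s,t}\phi$, $t\geq s$. It is continuous for $t>s$ and increasing in $\phi$. Setting $z(t,y):=\int\phi(x)Z^0(s,x;t,y)\,dx$, one has
\begin{equation}\label{eq:sand}
\int\phi(x)Z^{g(z)}(s,x;t,y)\,dx\leq u(t,y)\leq z(t,y).
\end{equation}
\end{prop}
\begin{proof}
Take $s=0$. Let $f_n(r):=\int_0^r\max(f',-n)$ for $r\geq0$, and $f_n(r):=ar$ for $r<0$. Then $f_n\in C^1(\R)$ and $-n\leq f_n'\leq a$. On $\R_+$ the sequence $(f_n)$ decreases, and it eventually equals $f$ on each bounded interval.

Let $u_n$ be the solution with the Lipschitz drift $f_n$. It solves \eqref{eq:lin} with $S=0$ and $V=a-f_n(u_n)/u_n\in[0,a+n]$, where $V:=0$ if $u_n=0$. By Lemma~\ref{lm:comp}, $0\leq u_n\leq z$. Hence $V\leq g(u_n)\leq g(z)$, and $u_n$ satisfies \eqref{eq:sand}.

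The difference $u_n-u_{n+1}$ solves \eqref{eq:lin} with zero datum, with $a-V$ a difference quotient of $f_n$, and with $S=(f_n-f_{n+1})(u_{n+1})\geq0$. So $u_n$ decreases to a limit $u$, which satisfies \eqref{eq:sand}. In the same way $u_n$, and hence $u$, is increasing in $\phi$. Since $z$ has bounded moments, dominated convergence shows that $u$ is a solution. Continuity follows from Kolmogorov's criterion as usual.

If $\hat u$ is any nonnegative solution, the same argument applied to $u_n-\hat u$ gives
\[
\E|u_n-\hat u|(t,y)\leq e^{at}\int_0^t\!\!\int p_{t-r}(y-x)\,\E(f_n-f)(\hat u(r,x))\,dx\,dr\longrightarrow0.
\]
Thus $\hat u=u$.
\end{proof}

By uniqueness, $u(t)=\Phi_{s,t}u(s)$. Suppose that $u(s)\geq\psi$ on an event $A\in\cF_s$, with $\psi\geq0$ bounded and deterministic. Then $u(t)\geq\Phi_{s,t}\psi$ on $A$, because $\Phi_{s,t}(1_A\psi)=1_A\Phi_{s,t}\psi$. Moreover, $\Phi_{s,t}\psi$ is independent of $\cF_s$. We call this \emph{restarting}. Taking expectations in the mild form of \eqref{eq:0} also gives
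\begin{equation}\label{eq:mean}
\E u(t,x)\leq\sup u_0+t\sup f.
\end{equation}

The proof of the next estimate is the argument of \cite[\S5]{Ma}, adapted to white noise on the line.

\begin{prop}\label{prop:D}
Let $\phi\geq0$ be bounded and deterministic, and $u(t)=\Phi_{0,t}\phi$. Then $u(t,y)\in\mathbb D^{1,2}$ and, for a.e.\ $(s,x)\in(0,t)\times\R$,
\[
0\leq D_{s,x}u(t,y)\leq z(s,x)\,Z^0(s,x;t,y).
\]
\end{prop}
\begin{proof}
Since $f_n'$ is bounded and continuous, $u_n(t,y)\in\mathbb D^{1,2}$ and its derivative satisfies the linearized equation (see \cite[\S2.4]{Nu} and \cite{NQ}). Thus, if $h$ is the indicator of a rectangle in $\R_+\times\R$, the field $\langle Du_n,h\rangle$ solves \eqref{eq:lin} with zero datum, $V=a-f_n'(u_n)$ and $S=hu_n$. Lemma~\ref{lm:comp} and $0\leq u_n\leq z$ give
\[
0\leq\langle Du_n(t,y),h\rangle\leq\int_0^t\!\!\int h(s,x)z(s,x)Z^0(s,x;t,y)\,dx\,ds.
\]
Using all rational rectangles, we obtain the asserted bounds for $Du_n$. The upper bound belongs to $L^2(\Omega\times(0,t)\times\R)$ by (Z3). Hence $u(t,y)\in\mathbb D^{1,2}$ and $Du_n(t,y)\to Du(t,y)$ weakly \cite[Lemma~1.2.3]{Nu}. The bounds pass to the weak limit.
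\end{proof}

\begin{coroll}\label{cor:loc}
Suppose in addition that $\phi\leq1$, and let $\cG$ be generated by the noise in $[0,t]\times[y-r,y+r]$. Then
\[
\E\bigl|u(t,y)-\E[u(t,y)\mid\cG]\bigr|^2\leq Ce^{Ct-r^2/(2t)}.
\]
\end{coroll}
\begin{proof}
Apply the Gaussian Poincar\'e inequality conditionally on $\cG$. By Proposition~\ref{prop:D} and (Z3), the left-hand side is at most
\[
\int_0^t\!\!\int_{|x-y|>r}\E|D_{s,x}u(t,y)|^2\,dx\,ds\leq Ce^{Ct}\int_0^t\!\!\int_{|x|>r}p_s(x)^2\,dx\,ds.
\]
The last integral is at most $\sqrt t\,e^{-r^2/(2t)}$.
\end{proof}

\section{Estimates behind the front}
We show that a solution of size $e^{-n}$ on a long interval reaches the level $\theta$ at a prescribed time of order $n$. In this section, and until Theorem~\ref{thm:tail}, $u$ is a nonnegative solution with an arbitrary bounded deterministic datum.

For the datum $A1_{[0,1]}$ one has $z=Ae^{\gamma t}\zeta$, with $\zeta$ as in Lemma~\ref{lm:max}. Therefore \eqref{eq:sand} gives
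\begin{equation}\label{eq:crude}
\Phi_{0,t}(A1_{[0,1]})(y)\geq Ae^{\gamma t}\zeta(t,y)\exp\Bigl(-\int_0^tg\bigl(Ae^{\gamma r}\sup_x\zeta(r,x)\bigr)\,dr\Bigr).
\end{equation}

\begin{lemma}\label{lm:grow}
There exists $\tau_0\geq1$ with the following property. If $n\geq1$ is an integer and $u(0)\geq e^{-n}1_{[0,1]}$, then
\[
\P\Bigl(\min_{[0,1]}u(n\tau_0)<e^{-R}\Bigr)\leq Ce^{-\kappa R}\qquad\text{for all }R\geq0.
\]
\end{lemma}
\begin{proof}
For $\tau\geq1$ let
\[
\omega:=\gamma\tau-2-\log\zeta^*_\tau+\min_{x,y\in[0,1]}\log G(0,x;\tau,y).
\]
By Lemmas \ref{lm:sheet} and \ref{lm:max}, $\omega$ has exponential tails and $\E\omega\geq\gamma\tau-C\tau^{1/3}$. Fix $\tau=\tau_0$ with $\E\omega>0$, then $\kappa>0$ with $\E e^{-\kappa\omega}\leq1$, and $A_0\in(0,1]$ with $\tau_0g(A_0e^{\gamma\tau_0})\leq1$.

Let $\mu_k:=\inf_{[0,1]}u(k\tau_0)$. The last factor in \eqref{eq:crude}, at $t=\tau_0$, is at least $e^{-1}$ whenever $A\zeta^*_{\tau_0}\leq A_0$. Using all rational $A<\min(\mu_0,A_0)/\zeta^*_{\tau_0}$, we find $\mu_1\geq\min(\mu_0,A_0)e^{1+\omega}$. Restarting gives likewise
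\[
\mu_{k+1}\geq\min(\mu_k,A_0)\,e^{1+\omega_k},
\]
with independent copies $\omega_k$ of $\omega$. Since $\log\mu_0+n\geq0$, iteration yields
\[
\log\mu_n\geq\log A_0+\min_{0\leq j<n}(\omega_j+\dots+\omega_{n-1}).
\]
Read the sums backwards from $n-1$. By the maximal inequality for nonnegative supermartingales, the minimum is below $-R$ with probability at most $e^{-\kappa R}$.
\end{proof}

\begin{lemma}\label{lm:supp}
For every $A_1>0$ one has $\P\bigl(\Phi_{0,1}(A_11_{[0,1]})(0)\geq2\theta\bigr)>0$.
\end{lemma}
\begin{proof}
Let $z:=e^{\gamma t}\zeta$. Choose $\eta>0$ such that, with positive probability, $z(1,0)\geq2\eta$ and $z\leq1/\eta$ on $(0,1]\times\R$. Let $z_{N,r}$ solve the same linear equation as $z$, with $a$ replaced by $a+N1_{\{|x|\leq r\}}$. Lemma~\ref{lm:comp}, with $a+N$ in place of $a$ and $V=N1_{\{|x|>r\}}$, shows that $z_{N,r}(t)\leq e^{Nt}z(t)$ and that $z_{N,r}(1,0)\to e^Nz(1,0)$ as $r\to\infty$.

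By Girsanov's theorem, $z_{N,r}$ and $z$ have equivalent laws up to time $1$. Hence, for every $N>0$, the event
\[
z(1,0)\geq\eta e^N,\qquad \sup_xz(t,x)\leq e^{Nt}/\eta\quad\text{for all }t\in(0,1]
\]
has positive probability. On this event, \eqref{eq:crude} with $A=4\theta e^{-N}/\eta$ gives
\[
\Phi_{0,1}(A1_{[0,1]})(0)\geq4\theta\exp\Bigl(-\int_0^1g(4\theta\eta^{-2}e^{-Nt})\,dt\Bigr).
\]
For large $N$ the right-hand side exceeds $2\theta$, and $A\leq A_1$.
\end{proof}

\begin{prop}\label{prop:hair}
There exists $B\geq1$ with the following property. Let $n,J\geq1$ be integers and $\ell:=(n+J)\tau_0+1$. If $u(0)\geq e^{-n}$ on $[0,2BJ^2]$, then
\[
\P\bigl(u(\ell,x)<\theta\text{ for all }x\geq0\bigr)\leq Ce^{-\kappa J}.
\]
\end{prop}
\begin{proof}
For $0\leq j<J$ set $x_j:=2BJj$ and
\[
U_j:=\Phi_{n\tau_0,\ell}\bigl(e^{-J}1_{[x_j,x_j+1]}\bigr)(x_j).
\]
By Lemma~\ref{lm:grow}, outside an event of probability $CJe^{-\kappa J}$ one has $u(n\tau_0)\geq e^{-J}$ on every $[x_j,x_j+1]$. In that case $u(\ell,x_j)\geq U_j$ for all $j$. Lemma~\ref{lm:grow} with $J$ in place of $n$ and a large fixed $R$, followed by Lemma~\ref{lm:supp}, gives $\P(U_j\geq2\theta)\geq2p$, with $p>0$ independent of $n$, $J$ and $B$.

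Apply Corollary~\ref{cor:loc} with $t=J\tau_0+1$ and $r=BJ$. If $B$ is large enough, it provides random variables $U_j'$ with $\E|U_j-U_j'|^2\leq Ce^{-J}$. They depend on the noise in non-overlapping strips, so they are independent. For large $J$ one has $\P(U_j'\geq3\theta/2)\geq p$, whence
\[
\P\bigl(\max_jU_j<\theta\bigr)\leq(1-p)^J+CJe^{-J}.\qedhere
\]
\end{proof}

\section{Estimates in the leading edge}
We now remove the exponential decay of the profile and pass to a moving frame. Set
\begin{equation}\label{eq:w}
w(t,y):=e^{\lambda(y-\rho t)}u(t,y+\lambda t),\qquad\text{so that}\qquad u(t,vt+y)=e^{-\lambda y}w(t,\rho t+y).
\end{equation}
Since $a-\lambda\rho-\lambda^2/2=1/24$, this change of variables turns $Z^0$ into
\[
\tG(s,x;t,y):=e^{(t-s)/24}p_{t-s}(y-x)\,\cZ(s,x+\lambda s;t,y+\lambda t).
\]
By (Z2), $\tG$ has the law of $G$. Its polymer measures are the sheared images of the original ones, and we write $\tG_b$ for the corresponding kernels with a wall. The upper bound in \eqref{eq:sand} becomes
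\begin{equation}\label{eq:up}
w(t,y)\leq\int w(s,x)\tG(s,x;t,y)\,dx.
\end{equation}
For the lower bound, let $\phi\geq0$ be deterministic, bounded and compactly supported, and put
\[
\phi^*:=\sup_{s<r\leq t,\ y\in\R}\int\phi(x)\tG(s,x;r,y)\,dx.
\]
Restart from $\phi$ at time $s$. Along a path that stays above $b$ in the moving frame, the function $z$ in \eqref{eq:sand} is at most $e^{\lambda(\rho t-b)}\phi^*$. Discarding all other paths, we obtain on the event $\{w(s)\geq\phi\}$
\begin{equation}\label{eq:low}
w(t,y)\geq\exp\Bigl(-(t-s)\,g\bigl(e^{\lambda(\rho t-b)}\phi^*\bigr)\Bigr)\int\phi(x)\tG_b(s,x;t,y)\,dx.
\end{equation}

The next lemma shows that leaving the wall and returning to it in time $\tau$ costs only $O(\tau^{1/3})$ in the exponent, with no logarithmic loss.

\begin{lemma}\label{lm:cross}
Let $\tau\geq2$ and $x,y\in[\rho\tau,\rho\tau+3\tau^{2/3}]$. If $w(0)\geq\psi$, where $0\leq\psi\leq1_{[x,x+1]}$, then
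\[
\P\Bigl(\min_{[y,y+1]}w(\tau)<e^{-R\tau^{1/3}}\int\psi\Bigr)\leq Ce^{-\kappa R}\qquad\text{for all }R\geq1.
\]
\end{lemma}
\begin{proof}
It suffices to prove the estimate with $CR$ in place of $R$ on the left. Use \eqref{eq:low} on $[0,\tau]$ with
\[
b:=\rho\tau-R\tau^{1/3},\qquad \phi:=e^{-(\lambda+2)R\tau^{1/3}}\psi.
\]
By Lemma~\ref{lm:max}, outside an event of probability $Ce^{-\kappa R}$ the argument of $g$ is at most $e^{-\tau^{1/3}}$. The first factor in \eqref{eq:low} is then bounded below by a positive constant. It remains to show that, outside an event of probability $Ce^{-\kappa R}$,
\begin{equation}\label{eq:cross}
\tG_b(0,x';\tau,y')\geq e^{-CR\tau^{1/3}}\qquad\text{for all }x'\in[x,x+1],\ y'\in[y,y+1].
\end{equation}

Let $k_0$ be the integer with $1\leq2^{-k_0}\tau<2$. Partition $[0,\tau]$ by the points $2^{-k}\tau$ and $\tau-2^{-k}\tau$, $1\leq k\leq k_0$. Each interval has length $2^{-k}\tau$ for some $k\leq k_0$, and each length occurs at most four times. We guide the polymer along the curve
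\[
h(r):=x+(y-x)\frac r\tau+\sqrt R\,\tau^{2/3}\Bigl(\frac{\min(r,\tau-r)}\tau\Bigr)^{3/5}.
\]
Let $[r,r']$ be an interval of the partition, of length $\Delta=2^{-k}\tau$, and put $R_k:=\sqrt R\,2^{k/15}$. Since $R_k\Delta^{2/3}=\sqrt R\,\tau^{2/3}2^{-3k/5}\geq1$, one has
\[
|h(r')-h(r)|+1\leq CR_k\Delta^{2/3},\qquad \min\bigl(h(r),h(r')\bigr)\geq b+\tfrac12R_k\Delta^{2/3}.
\]
For an interior interval, the second inequality holds because both endpoints are at distance at least $\Delta$ from $\{0,\tau\}$. For the two extreme intervals, it holds because $h\geq b+R\tau^{1/3}$ and $R_k\Delta^{2/3}=\sqrt R\,\tau^{1/15}\Delta^{3/5}\leq2R\tau^{1/3}$.

Apply Lemma~\ref{lm:sheet} with $(x_0,y_0)=(h(r),h(r'))$, and Lemma~\ref{lm:tube}. Outside an event of probability $Ce^{-\kappa R_k^2}$,
\[
\tG_b(r,x';r',y')\geq\exp\bigl(-CR_k^2\Delta^{1/3}\bigr)=\exp\bigl(-CR\tau^{1/3}2^{-k/5}\bigr)
\]
for all $x'\in h(r)+[0,1]$ and $y'\in h(r')+[0,1]$. The exceptional probabilities add up to at most $Ce^{-\kappa R}$, and the exponents are summable in $k$. Restricting the Chapman--Kolmogorov integral for $\tG_b$ to these unit intervals gives \eqref{eq:cross}.
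\end{proof}

\begin{prop}\label{prop:front}
Let $\tau$ exceed a suitable constant, and let $x\in[\rho\tau,\rho\tau+2\tau^{2/3}]$. Suppose that $w(0)\geq\psi$, where $0\leq\psi\leq1_{[x,x+1]}$ and $\int\psi\geq e^{-\tau^{1/3}}$. Then
\[
\P\bigl(u(\tau,y)<\theta\text{ for all }y\geq v\tau-R\tau^{1/3}\bigr)\leq Ce^{-\kappa R}\qquad\text{for }1\leq R\leq\tau^{1/4}.
\]
\end{prop}
\begin{proof}
Again we may replace $R$ by $CR$ on the left. Set
\[
J:=\lceil R\rceil,\quad n:=\bigl\lceil(R+1)\tau^{1/3}+2\lambda BJ^2\bigr\rceil,\quad \ell:=(n+J)\tau_0+1,\quad \tau':=\tau-\ell.
\]
Then $\ell\leq CR\tau^{1/3}\leq C\tau^{7/12}$ and $J^2\leq C\tau^{1/2}$. For large $\tau$, both $x$ and the interval $\rho\tau'+[0,2BJ^2]$ therefore lie in $[\rho\tau',\rho\tau'+3(\tau')^{2/3}]$. By Lemma~\ref{lm:cross} and a union bound, $w(\tau')\geq e^{-(R+1)\tau^{1/3}}$ on $\rho\tau'+[0,2BJ^2]$, outside an event of probability $CJ^2e^{-\kappa R}$.

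By \eqref{eq:w}, this implies $u(\tau')\geq e^{-n}$ on $v\tau'+[0,2BJ^2]$. Restart at time $\tau'$ and apply Proposition~\ref{prop:hair}. Outside a further event of probability $Ce^{-\kappa J}$, we find $y\geq v\tau'\geq v\tau-CR\tau^{1/3}$ with $u(\tau,y)\geq\theta$.
\end{proof}

We can now bound the fluctuations. From here on $u_0$ is as in \S\ref{ssec:ass}.

\begin{thm}\label{thm:tail}
In each of the cases \textup{(a)}, \textup{(b)}, \textup{(c)}, for all sufficiently large $T$ and all $R\geq1$,
\[
\P\bigl(|X_T-vT|>RT^{1/3}\bigr)\leq C\exp\bigl(-\kappa R^{3/8}\bigr).
\]
\end{thm}
\begin{proof}
Since $w(0)$ is bounded, \eqref{eq:up} and Lemma~\ref{lm:sheet} with $x_0=y_0=\rho T$ give
\[
u(T,vT+y)\leq\exp\bigl(-\lambda y+2T^{-1/3}|y|+(K+C)T^{1/3}\bigr)\qquad\text{for all }y.
\]
For large $T$ it follows that $X_T-vT\leq C(K+1)T^{1/3}$, which settles the upper tail.

For the lower tail with $R\leq T^{1/4}$, use Proposition~\ref{prop:front} with $\tau=T$, $x=\rho T$ and $\psi=\min(w(0),1)1_{[x,x+1]}$. The integral of $\psi$ is bounded below uniformly in $T$. If $T^{1/4}<R\leq vT^{2/3}$, use the bound for $T^{1/4}$ and note that $T^{1/4}\geq(R/v)^{3/8}$. Larger deviations are impossible because $X_T\geq0$.
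\end{proof}

\section{The directed landscape with a wall}
We define the limit variables by imposing the wall at finitely many times. In cases (a) and (b), for $t>0$ and $n\in\mathbb N$, let $N:=2^n$, $t_i:=it/N$, and
\begin{equation}\label{eq:Hn}
H_n(t):=\sup\sum_{i=1}^N\cL(t_{i-1},x_{i-1};t_i,x_i).
\end{equation}
The supremum is over $x_0,\dots,x_{N-1}\geq0$ and $x_N=0$, with the further constraint $x_0=0$ in case (a). In case (c) we use the same formula with $N=1$ for every $n$, $x_1=0$, and $x_0\in\R$ arbitrary.

By the composition rule for $\cL$, the variables $H_n(t)$ decrease with $n$ and are bounded by $\sup_x\cL(0,x;t,0)<\infty$. Let $H(t)\in[-\infty,\infty)$ be their limit. We write $H_n:=H_n(1)$ and $H:=H(1)$. By scaling, $H(t)$ has the law of $t^{1/3}H$.

We also need a version that keeps away from the wall. For $\delta\in(0,1/4)$ put $\eps:=\delta^{2/3}$. Let $s_0:=\delta$ in case (a), and $s_0:=0$ otherwise. Define $H_n^\delta$ as in \eqref{eq:Hn}, but with $(t_i)$ the uniform partition of $[s_0,1-\delta]$ and with $0$ replaced by $\eps$ in all constraints on $(x_i)$. Let $H^\delta:=\lim_nH_n^\delta$. By translation invariance,
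\begin{equation}\label{eq:Hd}
H^\delta\text{ has the law of }(1-\delta-s_0)^{1/3}H.
\end{equation}

Dauvergne and Zhang \cite{DaZh} suggest that their half-space directed landscape with a repulsive boundary can be described by restricting the paths of $\cL$ to a half-plane. We need only the following one-point statement in this direction.

\begin{prop}\label{prop:law}
The law of $H$ is $F_{\rm GSE}$ in case \textup{(a)} and $F_{\rm GUE}$ in case \textup{(b)}. In case \textup{(c)} the law of $2^{2/3}H$ is $F_{\rm GOE}$.
\end{prop}
\begin{proof}
Case (c) was recalled in \S\ref{ssec:lim}. In the other cases, let $\Xi_k$ be the corresponding variable in (P2) and let $\chi$ have its limit law. By (P1) and Skorokhod's theorem we may assume that $\Lambda_k\to\cL$ almost surely. We shall use the following elementary fact. If two lattice paths are defined on the same time interval, their pointwise minimum and maximum are lattice paths with the same total value.

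\smallskip\noindent\emph{$H$ dominates $\chi$.} Let $\pi$ be optimal for $\Xi_k$. Let $\pi'$ be the optimal unrestricted path to $(1,M)$, from $(0,M)$ in case (a) and from $\{t=0\}$ in case (b). By (P3), $\pi'$ stays in $[0,2M]$ outside an event of probability $Ce^{-\kappa M}+o(1)$. In that case $\pi\wedge\pi'$ is admissible for the first problem and $\pi\vee\pi'$ for the second, so both are optimal.

Thus $\Xi_k$ is attained by a path in $[0,2M]$. It is therefore at most the expression \eqref{eq:Hn} with $\Lambda_k$ in place of $\cL$ and with all $x_i\leq2M$. This expression converges to a limit not exceeding $H_n$. Letting $k$, $M$ and $n$ tend to infinity in this order, we see that $H$ stochastically dominates $\chi$. In particular, $H$ is finite.

\smallskip\noindent\emph{$\chi$ dominates $H$.} Let $(t_i)$ be the partition defining $H_n^\delta$. By (P3), the $N$ optimal paths from $(t_{i-1},\eps)$ to $(t_i,\eps)$ are all nonnegative, outside an event of probability $CN\exp(-\kappa\eps N^{2/3})+o(1)$. Taking maxima with these paths shows that then $\Lambda_k^+(t_{i-1},x;t_i,y)=\Lambda_k(t_{i-1},x;t_i,y)$ for all $x,y\geq\eps$. Concatenating paths along an almost optimal sequence for $H_n^\delta\geq H^\delta$, we obtain
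\begin{equation}\label{eq:conc}
\Xi_k\geq\Lambda_k^+(0,0;\delta,\eps)+H^\delta+\Lambda_k^+(1-\delta,\eps;1,0)-o(1),
\end{equation}
where the first term is absent in case (b).

To bound the first term, take the maximum and minimum of the optimal nonnegative path from $(0,0)$ to $(\delta,0)$ and the optimal unrestricted path from $(0,0)$ to $(\delta,\eps)$. This gives
\[
\Lambda_k^+(0,0;\delta,\eps)\geq\Lambda_k^+(0,0;\delta,0)+\Lambda_k(0,0;\delta,\eps)-\Lambda_k(0,0;\delta,0).
\]
By (P1), (P2) and $\eps=\delta^{2/3}$, each term on the right converges in law to $\delta^{1/3}$ times a finite variable whose law does not depend on $\delta$. The other boundary term in \eqref{eq:conc} is handled by time reversal. Let $k\to\infty$, then $n\to\infty$, and then $\delta\to0$. By \eqref{eq:Hd}, $\chi$ stochastically dominates $H$.
\end{proof}

\section{The limit law of the front}
Set
\[
Y_T:=\frac{\lambda(X_T-vT)}{\sigma_T},\qquad
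\cL_T(s,x;t,y):=\sigma_T^{-1}\log\tG(Ts,\rho T+d_Tx;Tt,\rho T+d_Ty).
\]
Fix a sequence $T\to\infty$. By \eqref{eq:Wu}, (Z2) and Skorokhod's theorem, we may realize one copy of the noise for each $T$ on a common probability space, in such a way that $\cL_T\to\cL$ locally uniformly almost surely. Restarting always refers to the filtration of the copy in question. We write $o_\P(1)$ for terms that tend to zero in probability.

\begin{prop}\label{prop:ub}
One has $Y_T\leq H+o_\P(1)$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:tail}, $|X_T-vT|\leq\sqrt T$ with probability tending to one. For large $T$ this implies $X_T>0$, hence $u(T,X_T)\geq\theta$. In view of \eqref{eq:w} and $H_n\downarrow H$, it suffices to prove for each fixed $n$ that
\begin{equation}\label{eq:goal}
\sigma_T^{-1}\log\sup_{|y|\leq\sqrt T}w(T,\rho T+y)\leq H_n+o_\P(1).
\end{equation}

Consider first cases (a) and (b), where $\rho=0$, and let $t_i=i/N$. Apply \eqref{eq:up} successively at the times $Tt_{N-1},\dots,Tt_0$, each time splitting the integral at $-\sqrt T$. With $x_N=y$, this gives
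\begin{equation}\label{eq:split}
\begin{split}
w(T,y)\leq{}&\int_{[-\sqrt T,\infty)^N}w(0,x_0)\prod_{i=1}^N\tG(Tt_{i-1},x_{i-1};Tt_i,x_i)\,dx_0\cdots dx_{N-1}\\
&+\sum_{i=0}^{N-1}\int_{-\infty}^{-\sqrt T}w(Tt_i,x)\,\tG(Tt_i,x;T,y)\,dx.
\end{split}
\end{equation}
By Lemma~\ref{lm:sheet}, for $|y|\leq\sqrt T\leq|x|$,
\[
\tG(Tt_i,x;T,y)\leq\exp\bigl(K_iT^{1/3}+2(N/T)^{1/3}|x|\bigr),
\]
where the variables $K_i$ are tight as $T\to\infty$. By \eqref{eq:mean}, $\E w(Tt_i,x)\leq CTe^{\lambda x}$. This is the step at which the saturation of $f$ creates the wall. Markov's inequality shows that, with probability tending to one, the sum in \eqref{eq:split} is at most $e^{-\kappa\sqrt T}$ for all $|y|\leq\sqrt T$. It is thus negligible in \eqref{eq:goal}. In case (a) the same holds for the part of the first integral where $x_0>\sqrt T$, because $w(0,x)\leq Ce^{-(\lambda_0-c)x}$.

After rescaling, what remains is at most
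\begin{equation}\label{eq:lap}
Cd_T^N\int_{\mathcal D_T}\exp\Bigl(\sigma_T\sum_{i=1}^N\cL_T(t_{i-1},x_{i-1};t_i,x_i)\Bigr)\,dx_0\cdots dx_{N-1}.
\end{equation}
Here $|x_N|\leq\sqrt T/d_T\to0$, and $\mathcal D_T$ lies within distance $o(1)$ of the constraint set in \eqref{eq:Hn}. In case (c), \eqref{eq:up} directly gives the bound \eqref{eq:lap} with $N=1$ and $\mathcal D_T=\R$.

Write $\mathbf x=(x_0,\dots,x_{N-1})$. By Lemma~\ref{lm:sheet}, for $|x_N|\leq1$ the sum in \eqref{eq:lap} is at most $K'_T-\kappa_n|\mathbf x|^2$, with $(K'_T)$ tight and $\kappa_n>0$. On $\{|\mathbf x|\leq M\}$ we use instead the uniform convergence of $\cL_T$ and the continuity of $\cL$. Hence $\sigma_T^{-1}$ times the logarithm of \eqref{eq:lap} is at most
\[
\max\bigl(H_n,\,K'_T-\kappa_nM^2/2\bigr)+o(1),
\]
uniformly in $x_N$. Since $M$ is arbitrary, \eqref{eq:goal} follows.
\end{proof}

\begin{prop}\label{prop:lb}
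For every $\delta\in(0,1/4)$,
\[
\limsup_{T\to\infty}\P\bigl(Y_T<H^\delta-5\delta^{1/6}\bigr)\leq C\exp\bigl(-\kappa\delta^{-1/6}\bigr).
\]
\end{prop}
\begin{proof}
Put $R:=\delta^{-1/6}$, $\tau:=\delta T$, $T':=(1-\delta)T$ and $I:=\rho T+\eps d_T+[0,1]$. Note that
\[
\eps d_T=2^{1/3}\tau^{2/3},\qquad R\tau^{1/3}=2^{1/3}\delta^{1/6}\sigma_T.
\]
Fix $n$ and $M>1$, and let $(t_i)$ be the partition defining $H_n^\delta$. Throughout, $T$ is large.

\smallskip\noindent\emph{Step 1: leaving the wall.} We choose a deterministic $\phi\leq1$ with $w(Ts_0)\geq\phi$. In case (a) take $\phi:=e^{-R\tau^{1/3}}1_I$. By Lemma~\ref{lm:cross} with $x=0$, the inequality holds outside an event of probability $Ce^{-\kappa R}$. In cases (b) and (c) take $\phi$ to be a small positive constant times the indicator of $d_T[\eps,M]$ and of $\rho T+d_T[-M,M]$, respectively. These intervals lie in $\R_+$, so the inequality holds surely.

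\smallskip\noindent\emph{Step 2: the linear stage.} Use \eqref{eq:low} on $[Ts_0,T']$, with $b:=\eps d_T/2$ in cases (a) and (b), and $b:=\rho T-T^{3/4}$ in case (c). In all cases $b-\rho T'\geq\eps d_T/2$. Cover the support of $\phi$ by $O(T^{2/3})$ unit intervals. Lemma~\ref{lm:max} then shows that $\phi^*\leq e^{\sqrt T}$ with probability tending to one. Hence the first factor in \eqref{eq:low} tends to $1$ in probability.

By Lemma~\ref{lm:tube}, outside an event of probability $CN\exp(-\kappa\eps^2N^{4/3})+o(1)$, one has $\tG_b\geq\frac12\tG$ on each time interval $[Tt_{i-1},Tt_i]$. This holds for all endpoints whose rescaled position is at least $\eps$ in cases (a) and (b), and at least $-M$ in case (c).

Let $H^\delta_{n,M}$ be the supremum defining $H_n^\delta$ with the extra constraint $|x_0|<M$, and take an almost optimal sequence $(x_i)$ for it. Restrict the Chapman--Kolmogorov integral for $\tG_b$ to the intervals $\rho T+d_Tx_i+[0,1]$. Outside the exceptional events above, the locally uniform convergence of $\cL_T$ gives
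\[
\Gamma_T:=\sigma_T^{-1}\log\min_Iw(T')\geq H^\delta_{n,M}-2\delta^{1/6}-o_\P(1).
\]
The variable $\Gamma_T$ depends on neither $n$ nor $M$, and $H^\delta_{n,M}\uparrow H_n^\delta\geq H^\delta$ as $M\to\infty$. Letting $T$, $M$ and $n$ tend to infinity in this order, we get
\begin{equation}\label{eq:Gam}
\limsup_{T\to\infty}\P\bigl(\Gamma_T<H^\delta-3\delta^{1/6}\bigr)\leq Ce^{-\kappa R}.
\end{equation}

\smallskip\noindent\emph{Step 3: returning to the front.} The integer $j_T:=\lfloor\min(\sigma_T\Gamma_T/\lambda,\sqrt T)\rfloor$ is $\cF_{T'}$-measurable, and $w(T')\geq e^{\lambda j_T}1_I$. Fix an integer $j$ with $|j|\leq\sqrt T$, and consider the shifted solution $\hat u(t,x):=u(T'+t,x+vT'+j)$. Its transform \eqref{eq:w} is
\[
\hat w(t,y)=e^{-\lambda j}w(T'+t,y+\rho T'+j).
\]
On $\{j_T=j\}$ we thus have $\hat w(0)\geq1_{[x,x+1]}$, where
\[
x=\rho\tau+2^{1/3}\tau^{2/3}-j\in[\rho\tau,\rho\tau+2\tau^{2/3}].
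\]
Restart at time $T'$ and apply Proposition~\ref{prop:front}. Conditionally on $\{j_T=j\}$, one has $X_T\geq vT+j-R\tau^{1/3}$ outside an event of probability $Ce^{-\kappa R}$. Summing over $j$, we find that on $\{j_T\geq-\sqrt T\}$, and outside an event of probability $Ce^{-\kappa R}$,
\[
Y_T\geq\min\bigl(\Gamma_T,\lambda\sqrt T/\sigma_T\bigr)-2\delta^{1/6}.
\]
Since $H^\delta$ is finite and $\sqrt T/\sigma_T\to\infty$, the claim follows from \eqref{eq:Gam}.
\end{proof}

The two bounds match, and we obtain the main result.

\begin{thm}\label{thm:main}
Let $f$ and $u_0$ be as in \S\ref{ssec:ass}, and let $\theta>0$. As $T\to\infty$,
\[
\P\Bigl(\frac{\lambda(X_T-vT)}{(T/2)^{1/3}}\leq s\Bigr)\longrightarrow
\begin{cases}
F_{\rm GSE}(s)&\text{in case \textup{(a)}},\\
F_{\rm GUE}(s)&\text{in case \textup{(b)}},\\
F_{\rm GOE}(2^{2/3}s)&\text{in case \textup{(c)}},
\end{cases}
\]
for every $s\in\R$, and all moments converge. In particular,
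\[
\operatorname{Var}X_T\sim\lambda^{-2}(T/2)^{2/3}\operatorname{Var}H.
\]
In cases \textup{(a)} and \textup{(b)}, the process $t\mapsto c\,(X_{tT}-ctT)/(T/2)^{1/3}$, $t>0$, converges to $H(\cdot)$ in the sense of finite-dimensional distributions.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:law}, $H$ has the stated distribution function, which is continuous. Proposition~\ref{prop:ub} gives $\liminf\P(Y_T\leq s)\geq\P(H\leq s)$. Proposition~\ref{prop:lb} and \eqref{eq:Hd}, with $\delta\to0$, give $\limsup\P(Y_T\leq s)\leq\P(H\leq s)$. The sequence $T\to\infty$ was arbitrary, so $Y_T\to H$ in law. Theorem~\ref{thm:tail} provides the uniform integrability needed for the moments.

In the coupling above, $\arctan H-\arctan Y_T$ has mean tending to zero, and its negative part tends to zero in $L^1$ by Proposition~\ref{prop:ub}. Hence $Y_T\to H$ in probability. Now let $\rho=0$ and $t>0$. The field $\cL_{tT}$, built from the same copy of the noise as $\cL_T$, is a deterministic rescaling of $\cL_T$, so it converges almost surely to the corresponding rescaling of $\cL$. What we have just proved gives $c(X_{tT}-ctT)/\sigma_T\to H(t)$ in probability. This holds jointly for any finite set of times.
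\end{proof}

\begin{rmk}
If the noise term is $\beta u\xi$ with $\beta>0$, then $u(t/\beta^4,x/\beta^2)$ solves \eqref{eq:0} with drift $\beta^{-4}f$. Theorem~\ref{thm:main} therefore holds whenever $a>\beta^4/24$, with $c=\sqrt{2a-\beta^4/12}$ and with $(\beta^4T/2)^{1/3}$ in place of $(T/2)^{1/3}$. The threshold cannot be lowered: if $a<\beta^4/24$, then \eqref{eq:sand} and Lemma~\ref{lm:sheet} show that $u(t,x)\to0$ in probability, uniformly in $x$. We do not treat the borderline value $a=\beta^4/24$.
\end{rmk}

\end{document}
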